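\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\T}{\mathbb{T}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}\newcommand{\D}{\mathcal{D}}\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}\newcommand{\G}{\mathcal{G}}\newcommand{\Sh}{\mathcal{S}}
\newcommand{\DD}{\mathsf{D}}\newcommand{\norm}[1]{\|#1\|}
\newtheorem{thm}{Theorem}\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}\newtheorem{defi}{Definition}
\theoremstyle{remark}\newtheorem{rmk}{Remark}

\title{A Self-Sustained Dual Cascade for\\ Damped Stochastic 2-dimensional Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kraichnan's dual cascade is established for the vorticity equation on a non-square rectangular
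torus, with friction, hyperviscosity of high order, and a fixed Gaussian force on finitely many
non-zonal modes of arbitrarily small scale. As dissipation vanishes, and up to a small error, all
the injected energy is carried to the gravest modes, which are not forced, and the remaining
enstrophy is carried beyond Kraichnan's dissipation wavenumber. This regime is reached from an open
set of data and lasts for a stretched exponentially long time. It describes every stationary
solution once the force is perturbed by Poissonian kicks of vanishing power.
\end{abstract}

\section{Introduction}

This paper studies the transfer of energy and enstrophy between scales in a 2-dimensional
incompressible fluid that is stirred at random and weakly damped. On a torus $\T^2$ we consider
\begin{equation}\label{model}
d\omega+u\cdot\nabla\omega\,dt=-\nu\big(\alpha+(-\Delta)^s\big)\omega\,dt+dW+d\Sigma,
\qquad u=\nabla^\perp\Delta^{-1}\omega,
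\end{equation}
in the limit $\nu\to0$. Here $\nabla^\perp=(-\partial_y,\partial_x)$, the friction coefficient is
$\alpha\nu\geq0$, $W$ is a smooth Wiener process independent of $\nu$, and $\Sigma$ is either zero or
a compound Poisson process with very rare jumps. Kraichnan \cite{Kr} predicted that the injected
energy travels to large scales and the injected enstrophy to small ones, and that in a finite box
the energy accumulates in the gravest modes, forming a \emph{condensate}. Gaussian forcing, friction
and hyperviscosity are the usual setting for numerical tests of this prediction, see \cite{BE}.

Our starting point is the work of Grotto \cite{Gr}, who built stationary solutions of the damped
Euler equation driven by space-time white noise or by Poissonian vortices. Their fixed time laws are
those of the linear equation, so they carry no cascade, and \cite{Gr} indicates spatially correlated
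forces as the next case to be understood.

For such forces, the flux laws of the dual cascade have been derived from unproved assumptions of
anomalous dissipation \cite{BCPW,Du}. At fixed friction there is no enstrophy anomaly \cite{CR,BF}.
When all dissipation is proportional to $\nu$, rescaled stationary measures converge along
subsequences to invariant measures of Euler's equation, see \cite{Ku,KS,GSV}, and \cite{La} for
hyperviscosity. Whether the balance relations survive this limit is left open in
\cite[Section 5.2]{KS2}. Non-vanishing fluxes are known for passive scalars \cite{BCZ,BBPS}, and
condensation bounds for Galerkin systems with an added random stirring \cite{SW}. We know of no
earlier proof that the nonlinear equation, driven at small scales by a fixed smooth force, sustains
non-vanishing fluxes in both directions.

We prove that it does, and we compute the fluxes. A large Kolmogorov flow $\cos(y-y_0)$ shears the
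injected vortices to very small scales. In doing so it absorbs their energy, and this maintains it
against dissipation. The picture is familiar from formal quasi-linear theories \cite{BNT,LBFKL}. The
difficulty is to justify it over times much longer than $1/\nu$, from perturbations whose relative
size does not vanish with $\nu$.

The main tool is a cubic functional, bounded in terms of the $L^2$ norm of the non-zonal vorticity,
which increases along Euler's evolution near Kolmogorov flow. In Fourier variables the linearised
equation resembles a Schr\"odinger equation with a repulsive potential, and our functional is the
corresponding Morawetz multiplier \cite{Mo}. Positive commutators were applied to linearised shear
flows in \cite{GNRS,WZ}, and inviscid damping for Kolmogorov flow was studied in \cite{BM,LX,WZZ}. We
combine the functional with Arnold's conserved quantity, enstrophy minus energy, to obtain a
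Lyapunov function for the nonlinear stochastic equation.

The results concern hyperviscosity of high order. Ordinary viscosity and friction alone remain open,
and so does the form of the spectrum.

\section{Preliminaries and Main Results}

Fix $\kappa>1$ and let $\T^2=\R/(2\pi\kappa^{-1}\Z)\times\R/(2\pi\Z)$, with normalised measure.
Functions are real with zero average, and $f_k$ are their Fourier coefficients, with
$k=(j,n)\in\kappa\Z\times\Z\setminus\{0\}$. We write
\[
\norm f_\beta^2=\sum|k|^{2\beta}|f_k|^2,\qquad \norm f=\norm f_0,\qquad |f|_{\ell^1}=\sum|f_k|,
\]
and $P_K$ is the projection on $|k|\le K$. Modes with $j=0$ are \emph{zonal}. The \emph{gravest}
modes are $k=(0,\pm1)$, and all others have $|k|^2\geq\Lambda:=\min(\kappa^2,4)>1$. We set
\[
\rho_k=1-|k|^{-2},\qquad \E=\norm\omega_{-1}^2=\norm u^2,\qquad Z(f)=\sum\rho_k|f_k|^2 .
\]
Euler's equation conserves $\E$ and $Z(\omega)$, and $Z(f)$ is comparable to $\norm{f-P_1f}^2$.

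\subsection{Random Forces}

Let $W=\sqrt2\sum_kb_k\beta_k(t)e^{\mathrm i(jx+ny)}$, where the $\beta_k$ are complex Brownian
motions with $\EE|\beta_k(t)|^2=t$, independent except for $\beta_{-k}=\bar\beta_k$. The amplitudes
$b_k=b_{-k}\ge0$ are fixed. We assume that the set of \emph{forced} modes $\{b_k>0\}$ is finite,
non-empty, and contains no zonal mode. Let $k_->1$ and $k_+$ be the least and the greatest length of
a forced mode. The inputs of enstrophy and energy, and their difference, are
\[
\eta=\sum b_k^2,\qquad\epsilon=\sum|k|^{-2}b_k^2,\qquad \zeta=\eta-\epsilon>0 .
\]
The process $\Sigma$ is independent of $W$ and jumps at rate $\lambda\geq0$. Its jumps are
independent copies of $\nu^{-1/2}(\xi'\cos y+\xi''\sin y)$, with $\xi',\xi''$ independent standard
Gaussians. It injects energy and enstrophy at rate $\lambda/2\nu$.

\subsection{Dissipation and Fluxes}

For $s\geq1$, equation \eqref{model} defines a strong Markov process in $L^2$, with paths in
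$L^2_{loc}H^s$ that are $L^2$-continuous between jumps. It\^o's formula applies, stationary solutions
exist, and their $L^2$ norms have moments of all orders. These standard facts are proved as for
$s=1$, see \cite[Chapter 2]{KS}.

Let $\langle\cdot\rangle$ be an expectation or a time average. The enstrophy dissipated by the mode
$k$, and Kraichnan's dissipation wavenumber, are
\[
\DD_k=\nu(\alpha+|k|^{2s})\langle|\omega_k|^2\rangle,\qquad K_\nu=\nu^{-1/(2s)} .
\]
The energy dissipated by the mode $k$ is $|k|^{-2}\DD_k$.

\begin{defi}\label{def}
The average $\langle\cdot\rangle$ displays a \emph{$\delta$-dual cascade} if
\[
\Big|\sum_{|k|=1}\DD_k-\epsilon\Big|\le\delta,\qquad
\sum_{1<|k|\le K_\nu}\DD_k\le\delta,\qquad
\Big|\sum_{|k|>K_\nu}\DD_k-(\eta-\epsilon)\Big|\le\delta .
\]
\end{defi}

For a stationary solution, the fluxes of enstrophy and energy out of $\{|k|\le K\}$ are
\[
\Pi_K=\EE\int P_K\omega\,(u\cdot\nabla\omega),\qquad
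\Pi^E_K=\EE\int(-\Delta)^{-1}P_K\omega\,(u\cdot\nabla\omega).
\]
By It\^o's formula, for $K\geq1$,
\begin{equation}\label{flux}
\Pi_K=\frac\lambda{2\nu}+\sum_{|k|\le K}(b_k^2-\DD_k),\qquad
\Pi_K^E=\frac\lambda{2\nu}+\sum_{|k|\le K}\frac{b_k^2-\DD_k}{|k|^2},
\end{equation}
and both right-hand sides vanish when $K=\infty$.

\subsection{Main Results}

The parameters $\kappa$, $\alpha$, $(b_k)$ are fixed throughout. In the first theorem the only force
is $W$.

\begin{thm}\label{thm1}
Let $\lambda=0$, $\delta>0$ and $0<r_0<R_0$. There are $s_0$ and $z_0>0$ with the following property.
Let $s\geq s_0$, and let $T_\nu$ satisfy $\nu T_\nu\to\infty$ and $T_\nu\le\exp(\nu^{-1/8})$. Then for
all small $\nu$ and all data with
\[
r_0\le\nu\norm{u_0}^2\le R_0,\qquad \nu\norm{\omega_0-P_1\omega_0}^2\le z_0,
\]
the time average over $[T_\nu,2T_\nu]$ displays a $\delta$-dual cascade with probability at least
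$1-\delta$.
\end{thm}

The second theorem makes no assumption on the solution other than stationarity.

\begin{thm}\label{thm2}
For every $\delta>0$ there is $s_0$ with the following property. Let $s\geq s_0$, and let
$\lambda=\lambda_\nu$ satisfy $\lambda_\nu\geq\exp(-\nu^{-1/8})$ and $\lambda_\nu/\nu\to0$. Then for all
small $\nu$ every stationary solution of \eqref{model} displays a $\delta$-dual cascade, and
\begin{align*}
|\Pi^E_K+\epsilon|&\le3\delta, & |\Pi_K+\epsilon|&\le3\delta &&\text{for }1\le K<k_-,\\
|\Pi^E_K|&\le3\delta, & |\Pi_K-(\eta-\epsilon)|&\le3\delta &&\text{for }k_+\le K\le K_\nu .
\end{align*}
\end{thm}

\begin{rmk}
The first range is as long as we please, since $k_-$ is arbitrary, and the second becomes infinite as
$\nu\to0$. Since $\epsilon\le\eta/k_-^2$, for large $k_-$ almost all the enstrophy goes to small
scales. Moreover, if $\mu$ is a weak limit of the laws of $\sqrt\nu\,\omega$, then
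$\int\sum(\alpha+|k|^{2s})|\omega_k|^2d\mu\le\epsilon+2\delta$. For small $\delta$ this is less than
$\eta$, so the enstrophy balance is lost in the limit.
\end{rmk}

\begin{rmk}
The kicks only start the condensate, and their power may vanish faster than any power of $\nu$. They
cannot simply be omitted from Theorem~\ref{thm2}. If all forced modes have the same length and
$\lambda=0$, the stationary Ornstein--Uhlenbeck process on those modes solves \eqref{model} and has no
flux. We do not know whether the kicks can be omitted for other forces.
\end{rmk}

\begin{rmk}
We take $s$ large so that the gravest modes are damped much less than all others, by a factor of
order $\Lambda^{-s}$. The estimates themselves use $s\geq6$. Some smoothness and the condition
$\kappa>1$ are natural for the method, since there are non-shear steady flows close to Couette flow in
low regularity \cite{LZ}, and close to Kolmogorov flow on the square torus \cite{CEW}.
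\end{rmk}

\section{A Monotone Quantity near Kolmogorov Flow}\label{sec:mor}

In this section constants depend only on $\kappa$. Write $\omega=g+w$, where $g=g(y)$ is the average
of $\omega$ in $x$, denoted by a bar, and write $g_p=g_{(0,p)}$. Let $(U,0)$ be the velocity of $g$,
and let $\psi=\Delta^{-1}w$, $u_w=\nabla^\perp\psi$. Euler's equation is
\begin{equation}\label{split}
\partial_tw=L_gw-u_w\cdot\nabla w-F,\qquad \partial_tg=F,
\end{equation}
where
\[
L_gw=-U\partial_xw-g'\partial_x\psi,\qquad
F=-\overline{u_w\cdot\nabla w}=-\partial_y\overline{w\,\partial_x\psi}
=-\partial_y^2\,\overline{\partial_x\psi\,\partial_y\psi}.
\]
The quantity that we shall control is
\[
X=\sum_{j\neq0}\sum_n|j|\,|k|^{-3}|w_k|^2,\qquad\text{for which}\quad\norm w_{-3/2}^2\le X\le\norm w^2 .
\]

\begin{lem}\label{lem:F}
We have $|F_p|\le C|p|^{5/2}X$, $|F|_{\ell^1}\le C\norm w_{7/2}^2$ and $\norm F_1\le C\norm w_2^2$.
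\end{lem}

\begin{proof}
For $k=(j,n)$ and $k'=(j,n-p)$ we have $|k'|\le2|p||k|$. The third expression of $F$ therefore gives
\[
|F_p|\le p^2\sum_{j,n}\frac{|j||k'|\,|w_k||w_{k'}|}{|k|^2|k'|^2}
\le\sqrt2\,|p|^{5/2}\sum_{j,n}\frac{|j|\,|w_k||w_{k'}|}{|k|^{3/2}|k'|^{3/2}}\le\sqrt2\,|p|^{5/2}X .
\]
The other two bounds follow from the first two expressions, since $\ell^1$ and $H^2$ are algebras.
\end{proof}

Let $\mathsf a(t)=t/\sqrt{1+t^2}$, and let $L$ be a large constant to be chosen below. For fixed
$j\neq0$ we drop $j$ from the notation and put
\[
\mu_n=j^2+n^2,\qquad\rho_n=1-\mu_n^{-1},\qquad f_n=\rho_nw_{(j,n)},\qquad J=L|j|,\qquad a(\xi)=\mathsf a(\xi/J).
\]
Note that $|a|\le1$, $0<a'(\xi)\le(j^2+\xi^2)^{-1/2}$ and $|a'''(\xi)|\le C(j^2+\xi^2)^{-3/2}$. Define
the symmetric bilinear form
\[
V_g(w,\tilde w)=\operatorname{Re}\sum_{j\ne0}\operatorname{sgn}j\sum_{n,n'}
g_{n-n'}\,a\Big(\frac{n+n'}2\Big)\bar f_n\tilde f_{n'},
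\]
and write $V_g(w)=V_g(w,w)$. It is linear in $g$, and
\begin{equation}\label{Vbound}
|V_g(w,\tilde w)|\le|g|_{\ell^1}\norm w\norm{\tilde w}.
\end{equation}

\begin{prop}\label{prop:mor}
For a suitable $L$, every zonal $g$ and non-zonal $w$ satisfy
\[
2V_g(w,L_gw)\geq\big(c\norm{P_1g}^2-C\norm{g-P_1g}_{7/2}^2\big)X .
\]
\end{prop}

\begin{proof}
\emph{Step 1: extraction of a square.} Since $U_p=\mathrm ig_p/p$, we have
\[
\rho_m(L_gw)_m=j\sum_{p\neq0}\frac{g_p}p\,\varsigma(m,m-p)f_{m-p},\qquad
\varsigma(m,m')=\rho_m\Big(1-\frac{(m-m')^2-1}{\mu_{m'}-1}\Big).
\]
Put $n'=n-p-q$ and $\bar n=(n+n')/2$. We add to the sum defining $V_g(w,L_gw)$ its complex conjugate,
in which we replace $(p,q,n,n')$ by $(-p,-q,n',n)$. This gives
\[
2V_g(w,L_gw)=\sum_j|j|\sum_{p,q,n}g_pg_q\,S\,\bar f_nf_{n'},\qquad
S=\frac{a(\bar n+\frac p2)\varsigma(n'+p,n')-a(\bar n-\frac p2)\varsigma(n-p,n)}p .
\]
Let $\pi_m=\rho_m\big(a(m+\frac12)-a(m-\frac12)\big)\geq0$. The non-negative quantity
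$\sum_j|j|\sum_m\pi_m|\sum_pg_pf_{m-p}|^2$ has the same form, with $S$ replaced by
$\frac12(\pi_{n'+p}+\pi_{n'+q})$. Hence $2V_g(w,L_gw)\geq\mathcal T[g,g]$, where
\[
\mathcal T[g,\tilde g]=\sum_j|j|\sum_{p,q,n}g_p\tilde g_q\,T\,\bar f_nf_{n'},\qquad
T=S-\tfrac12(\pi_{n'+p}+\pi_{n'+q}).
\]

\emph{Step 2: $|\mathcal T[g,\tilde g]|\le C\norm g_{7/2}\norm{\tilde g}_{7/2}X$.} Let $P=|p|+|q|$,
$\varrho=(j^2+\bar n^2)^{1/2}$ and $\phi_n=\mu_n^{-3/4}|f_n|$, so that $\sum_j|j|\sum_n\phi_n^2\le X$.

Suppose first that $P\le\varrho/2$. All the points at which $a$ and $\varsigma$ are evaluated lie
within $\varrho/2$ of $\bar n$. The two values of $\varsigma$ in $S$ are $1+O(p^2\varrho^{-2})$, and
they differ by $O(p^2P\varrho^{-3})$. By Taylor's formula, $S=a'(\bar n)+O(P^2\varrho^{-3})$. Also
$\pi_m=a'(m)+O(\varrho^{-3})$ at the two points $n'+p$ and $n'+q$, which are symmetric about $\bar n$.
Thus $|T|\le CP^2(\mu_n\mu_{n'})^{-3/4}$. These terms contribute at most
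$C(\sum p^2|g_p|)(\sum q^2|\tilde g_q|)X$, which is admissible.

Suppose now that $P>\varrho/2$. Then $|j|,|n|,|n'|\le3P$, and
\[
|T|\le C\big(1+|p|/\mu_n+|p|/\mu_{n'}\big)\le CP^3(\mu_n\mu_{n'})^{-3/4}.
\]
Consider the terms with $|q|\geq|p|$, the others being symmetric. For fixed $j$ and $p$, the
Cauchy--Schwarz inequality in $(q,n)$ gives
\[
\sum_q\sum_{|n|\le6|q|}|q|^3|\tilde g_q|\,\phi_n\phi_{n-p-q}\le C\norm{\tilde g}_{7/2}\sum_n\phi_n^2 .
\]
It remains to sum against $|g_p|$ and $|j|$.

\emph{Step 3: $\mathcal T[g,g]\geq cX$ for $g=2\cos y$.} Now $p,q\in\{\pm1\}$ and
$\varsigma(m,m\pm1)=\rho_m$. If $p=q$, then $S=\pi_{\bar n}$ and $T=0$. The terms with $p=-q$ give
$\mathcal T[g,g]=\sum_j|j|\sum_nt_n|f_n|^2$, where
\[
t_n=\rho_{n+1}\big(3a(n+\tfrac12)-a(n+\tfrac32)\big)-\rho_{n-1}\big(3a(n-\tfrac12)-a(n-\tfrac32)\big).
\]
We show that $t_n\geq c\mu_n^{-3/2}$. As $t_{-n}=t_n$, we may take $n\geq0$. The mean value theorem for
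third differences gives a point $\xi$ with $|\xi-n|\le\frac32$ such that
\[
t_n=\frac{4n}{\mu_{n+1}\mu_{n-1}}\big(3a(n+\tfrac12)-a(n+\tfrac32)\big)-\rho_{n-1}a'''(\xi).
\]
The first term is non-negative, because $a(\xi)/\xi$ decreases on $(0,\infty)$. For the second we use
$\mathsf a'''(t)=3(4t^2-1)(1+t^2)^{-7/2}$.

If $n\le J/4$ and $L\geq18$, then $|\xi|/J\le1/3$ and $\mathsf a'''(\xi/J)\le-1$. Hence
$t_n\geq(1-\kappa^{-2})J^{-3}\geq c\mu_n^{-3/2}$. For $n>J/4$ we note that, when $t>0$,
\[
t^3\mathsf a'''(t)\le12\,\mathsf a(t)\,t^4(1+t^2)^{-3}\le\tfrac{16}9\mathsf a(t).
\]
As $L\to\infty$ we therefore have, uniformly in $j$ and in $n>J/4$,
\[
n^3t_n\geq\big(8-\tfrac{16}9\big)a(n)-o(1)\geq6\,\mathsf a(\tfrac14)-o(1).
\]
The last expression exceeds $1$ for large $L$, and we fix such an $L$.

By translation in $y$ and homogeneity, $\mathcal T[P_1g,P_1g]\geq c\norm{P_1g}^2X$ for every $g$.
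Step~2 and Young's inequality conclude the proof.
\end{proof}

\section{Proof of the Main Results}

Let $s\geq6$. We replace $\omega$ by $\sqrt\nu\,\omega$ and use the time $\tau=\nu\Lambda^st$. In the
absence of kicks, \eqref{model} becomes
\begin{equation}\label{resc}
d\omega=-\theta^{-1}u\cdot\nabla\omega\,d\tau-D\omega\,d\tau+\sigma\,dW,
\end{equation}
with
\[
\theta=\nu^{3/2}\Lambda^s,\qquad\sigma^2=\Lambda^{-s},\qquad D_k=\sigma^2(\alpha+|k|^{2s}).
\]
In these variables $\DD_k=\sigma^{-2}D_k\langle|\omega_k|^2\rangle$. For $|k|>1$ we have
$D_k\geq(|k|^2/\Lambda)^6$, uniformly in $s$.

We first build a Lyapunov function for \eqref{resc}. We then show that solutions enter a regime in
which the non-zonal part is very small in $L^2$, and finally that they stay there.

Fix $r,R>0$ with $4r\le\epsilon/(1+\alpha)\le R/4$. The constants $c,C$ may depend on
$\kappa,\alpha,(b_k),r,R$, but \emph{not on $s$ or $\theta$}. The constants $c_s,C_s$ may also depend on
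$s$, while $C_\kappa$ depends only on $\kappa$. The symbol $o(1)$ refers to $\theta\to0$ at fixed $s$,
and is uniform in the initial datum. We always assume $\theta$ small, depending on $s$.

\subsection{A Lyapunov Function}

Let $N=\theta^{-7/(18s)}$, so that $N^{2s}=\theta^{-7/9}$ and $N^7\le\theta^{-1/2}$. We split the zonal
part as $g=g^1+h+g^>$, according to $|p|=1$, $1<|p|\le N$ and $|p|>N$. Set $G=g^1+h$ and
\[
\D(f)=\sum\rho_kD_k|f_k|^2,\qquad Z=Z(\omega),\quad \D=\D(\omega),\quad z=Z(g^>+w),\quad \mathsf d=\D(g^>+w).
\]
Then $X\le Cz$, $\norm{\omega-g^1}_6^2\le C\D$ and $\norm w_6^2\le C\mathsf d$. Interpolation gives
\begin{equation}\label{interp}
\norm w^2\le CX^{\frac45}\mathsf d^{\frac15},\qquad\norm w_1^2\le CX^{\frac23}\mathsf d^{\frac13},\qquad
\norm w_{7/2}^2\le CX^{\frac13}\mathsf d^{\frac23},
\end{equation}
and also $\norm w_\beta^2\le Cz^{1-\beta/6}\mathsf d^{\beta/6}$ for $0\le\beta\le6$. The first bound in
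\eqref{interp} implies $\norm w^2\le C\theta^{4/5}(X/\theta+\mathsf d)$. Since
$N^{2s}Z(g^>)\le\Lambda^s\mathsf d$, we obtain
\begin{equation}\label{coerc}
N^{2s}z\le C_s(X/\theta+\mathsf d).
\end{equation}

Write $\{H\}$ for the derivative of a functional $H$ along Euler's equation. The generator of
\eqref{resc} is $\A H=\theta^{-1}\{H\}+\LL H$, where $\LL$ generates the linear equation. Let
$\Gamma(H,H')$ be the rate of covariation of the martingale parts, and $\Gamma(H)=\Gamma(H,H)$. The
conservation laws give
\begin{align}
dZ&=2(\sigma^2\zeta-\D)\,d\tau+dM^Z,\label{Zbal}\\
d\E&=2\big(\sigma^2\epsilon-(1+\alpha)\sigma^2\norm{g^1}^2-\mathcal R\big)\,d\tau+dM^{\E},\label{Ebal}
\end{align}
where $\mathcal R=\sum_{|k|>1}|k|^{-2}D_k|\omega_k|^2\le C_\kappa\D$. The forced modes are non-zonal and
finite in number, so $\Gamma(Z)+\Gamma(\E)\le C\sigma^2X$.

For constants $\gamma,\delta_0\in(0,1)$ we define
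\[
Y=z-\gamma V_G(w),\qquad \G=\big\{r\le\E\le R,\ z+\norm h_{7/2}^2\le\delta_0\big\}.
\]

\begin{prop}\label{prop:lyap}
There is $\gamma$ such that the following holds for all small enough $\delta_0$, both constants being
independent of $s$. On $\G$ we have $z/2\le Y\le2z$, $\Gamma(Y)\le CX$, and
\begin{equation}\label{lyap}
\A Y\le-c\Big(\frac X\theta+\mathsf d\Big)+2\sigma^2\zeta+\frac C\theta z^{3/2}\mathsf d
+C_s\theta^{1/24}(1+\theta^{-3/4}z)(1+\mathsf d).
\end{equation}
\end{prop}

\begin{proof}
On $\G$ we have $\norm G_{7/2}^2\le R+1$, and $\norm{g^1}^2\geq r/2$ if $\delta_0$ is small. By
\eqref{Vbound}, $z/2\le Y\le2z$ for small $\gamma$. The derivative of $Y$ with respect to a forced mode
$(j,n)$ is at most $C|w_{(j,n)}|+C\sum_{n'}|G_{n-n'}||w_{(j,n')}|\le CX^{1/2}$. This bounds $\Gamma(Y)$.

\emph{Linear terms.} We have $\LL z=2\sigma^2\zeta-2\mathsf d$. The second order part of $\LL$
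annihilates $V_G(w)$, because $G$ has zero average and is not forced. With $k=(j,n)$ and $k'=(j,n-q)$,
\[
|\LL V_G(w)|=|2V_G(w,Dw)+V_{DG}(w)|\le2\sum_{j,n,q}|G_q|\big(D_{k'}+D_{(0,q)}\big)|w_k||w_{k'}| .
\]
If $|k|\geq s|q|$, then $|q|\le|k'|\le(1+1/s)|k|$, so the bracket is at most $C(D_kD_{k'})^{1/2}$.
Otherwise it is at most $C_s|q|^{2s}$. Since $\sum|q|^{2s}|G_q|\le CN^{2s-3}$, \eqref{coerc} gives
\[
|\LL V_G(w)|\le C\mathsf d+C_sN^{2s-3}z\le C\mathsf d+o(1)(X/\theta+\mathsf d).
\]
We fix $\gamma$ so small that $\LL Y\le2\sigma^2\zeta-\mathsf d+o(1)(X/\theta+\mathsf d)$.

\emph{Nonlinear terms.} Since $Z=z+Z(h)$ is conserved, Lemma~\ref{lem:F} yields
\[
|\{z\}|=|\{Z(h)\}|\le C\sum|p|^{5/2}|h_p|\,X\le C\norm h_{7/2}X .
\]
By \eqref{split},
\[
\{V_G(w)\}=2V_G(w,L_Gw)-2V_G(w,u_w\cdot\nabla w)+V_{P_NF}(w)+2V_G(w,L_{g^>}w).
\]
Proposition~\ref{prop:mor} shows that $\{z\}-2\gamma V_G(w,L_Gw)\le-c_1X$ when $\delta_0$ is small. By
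\eqref{Vbound}, Lemma~\ref{lem:F}, \eqref{interp} and $\norm{u_w}_\infty\le C\norm w_1$, the second and
third terms are bounded by
\[
Cz^{1/2}\norm w_1^2+Cz\norm w_{7/2}^2\le CX^{\frac23}(z^{\frac32}\mathsf d)^{\frac13}
+CX^{\frac13}(z^{\frac32}\mathsf d)^{\frac23}\le\frac{c_1}2X+Cz^{\frac32}\mathsf d .
\]
For the last term, the velocity $U^>$ of $g^>$ satisfies $\norm{U^>}_\infty\le C_sN^{-s}\mathsf d^{1/2}$,
and $\norm{\partial_yg^>}_\infty\le C_sN^{3/2-s}\mathsf d^{1/2}$. Here $N^{-s}=\theta^{7/18}$ and
$N^{3/2-s}\le\theta^{7/24}$. Using $\norm w_1\le Cz^{5/12}\mathsf d^{1/12}$, we get
\[
\theta^{-1}|V_G(w,L_{g^>}w)|\le C_s\theta^{-1}\big(\theta^{\frac7{18}}z^{\frac{11}{12}}
+\theta^{\frac7{24}}z\big)(1+\mathsf d)\le C_s\theta^{\frac1{24}}(1+\theta^{-\frac34}z)(1+\mathsf d).
\]
Adding these bounds gives \eqref{lyap}.
\end{proof}

We now fix $\delta_0$, also so small that $C_\kappa\delta_0\le r/4$ for the finitely many constants
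$C_\kappa$ below. We then fix $d_*\in(0,1)$, independent of $s$, such that $\D\le d_*$ implies
$Z+\norm h_{7/2}^2\le\delta_0/16$. Let
\[
\Sh=\big\{2r\le\E\le R/2,\ \D\le d_*,\ z\le\theta^{3/4}/16\big\}.
\]
This is a closed subset of $L^2$, so its hitting time is a stopping time.

\subsection{Entering the Sheared Regime}

\begin{prop}\label{prop:entry}
Let $4r\le\E(\omega_0)\le R/4$ and $Z_0=Z(\omega_0)$. The solution of \eqref{resc} hits $\Sh$ during
$[0,1]$ with probability at least $1-C(Z_0+\sigma^2)-o(1)$.
\end{prop}

\begin{proof}
We may assume $Z_0\le1$. Put $m=Z_0+\sigma^2$. By \eqref{Zbal}, $\EE\int_0^1\D\,d\tau\le Cm$. By
\eqref{Ebal}, $\EE|\E(\tau)-\E(0)|\le Cm$ for $\tau\le1$. So the expected time in $[0,1]$ during which
$\D>d_*$ or $\E\notin[2r,R/2]$ is at most $Cm$. It suffices to bound by $Cm+o(1)$ the expected time
spent in
\[
\mathcal B=\big\{2r\le\E\le R/2,\ \D\le d_*,\ z>\theta^{3/4}/16\big\}.
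\]

Let $\chi\in[0,1]$ be a smooth function of the pair $(\E,Z+\norm h_{7/2}^2)$. We choose it supported in
$(r,R)\times(-\infty,\delta_0)$ and equal to $1$ on $[2r,R/2]\times[0,\delta_0/2]$. Then $\chi=0$ outside
$\G$. Let
\[
\Phi(Y)=-4\theta^{4/5}(1+\theta^{-4/5}Y)^{-1/4},\qquad\Phi'(Y)=(1+\theta^{-4/5}Y)^{-5/4}.
\]
On $\G$ we have
\[
|\Phi|\le C\min(\theta^{4/5},\theta z^{-1/4}),\qquad\Phi'\le\min(1,C\theta z^{-5/4}),\qquad z\Phi'\le C\theta^{4/5}.
\]
Since $\Phi$ is concave,
\[
\A(\chi\Phi)\le\chi\Phi'\A Y+\Phi'\,\Gamma(Y,\chi)+\Phi\,\LL\chi+\theta^{-1}\Phi\,\{\chi\}.
\]
By \eqref{lyap}, the first term is at most $-c\chi\Phi'X/\theta+C(\sigma^2+\D)+o(1)(1+\D)$. The second is
at most $C\Phi'X\le C\theta^{4/5}$. The third is at most $C\theta^{4/5}(1+N^7\D)=o(1)(1+\D)$. In the
fourth, only $\norm h_{7/2}^2$ contributes to $\{\chi\}$, and Lemma~\ref{lem:F} gives
\[
|\{\chi\}|\le C\norm h_6\norm F_1\le C\D^{1/2}z^{2/3}\mathsf d^{1/3}\le Cz^{1/2}\D .
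\]
So the fourth term is at most $C\D$. As $|\chi\Phi|\le C\theta^{4/5}$, It\^o's formula yields
\[
\EE\int_0^1\chi\,\Phi'\,\frac X\theta\,d\tau\le Cm+o(1).
\]
On $\mathcal B$ we have $\chi=1$ and $\Phi'\geq c\theta z^{-5/4}$. Moreover
$Z(g^>)\le\Lambda^s\theta^{7/9}\le z/2$ there, so $\norm w^2\geq z/2$, and \eqref{interp} gives
$X\geq cz^{5/4}$. The integrand is thus at least $c$ on $\mathcal B$, as required.
\end{proof}

\subsection{Persistence}

Let $T_\theta=\exp(\theta^{-1/11})$ and $K=K_\nu$. Then $K^{2s}=C_s\theta^{-2/3}$.

\begin{prop}\label{prop:pers}
Let $\sigma$ be smaller than a constant independent of $s$, and let $\omega_0\in\Sh$. With probability
$1-o(1)$, for every interval $I\subset[0,T_\theta]$ each of
\[
\int_I\D(P_K\omega)\,d\tau,\qquad\Big|\int_I(\D-\sigma^2\zeta)\,d\tau\Big|,\qquad
\sigma^2\Big|\int_I\big((1+\alpha)\norm{g^1}^2-\epsilon\big)\,d\tau\Big|
\]
is at most $C+(C\sigma^4+o(1))|I|$.
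\end{prop}

\begin{proof}
Let $\tau_*$ be the first time at which $\E\notin(r,R)$, or $z+\norm h_{7/2}^2\geq\delta_0$, or
$z\geq\theta^{3/4}$.

\emph{Step 1: martingales.} Let $M$ be the martingale part of $Y$, $Z$ or $\E$, stopped at $\tau_*$.
Then $d\langle M\rangle\le CX\,d\tau$. For each fixed $\tau_1$, the exponential martingale inequality
gives
\[
\PP\Big(\exists\,\tau_2>\tau_1:\ |M_{\tau_2}-M_{\tau_1}|>\theta^{-9/10}\int_{\tau_1}^{\tau_2}X\,d\tau
+\theta^{4/5}\Big)\le2\exp(-c\theta^{-1/10}).
\]
Take a union bound over $\tau_1\in\theta^2\mathbb N\cap[0,T_\theta]$, and use $X\le C$ between grid
points. With probability $1-o(1)$, all three martingales satisfy
\begin{equation}\label{mart}
|M_{\tau_2}-M_{\tau_1}|\le\theta^{1/10}\int_I\frac X\theta\,d\tau+3\theta^{4/5}
\end{equation}
for all $I=[\tau_1,\tau_2]\subset[0,\tau_*\wedge T_\theta]$. From now on we work on this event and on
such intervals.

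\emph{Step 2: the non-zonal part.} Before $\tau_*$ we have $\theta^{-1}z^{3/2}\le\theta^{1/8}$, and the
last term of \eqref{lyap} is $o(1)(1+\mathsf d)$. Together with \eqref{mart}, this gives
\begin{equation}\label{path}
Y(\tau_2)+c\int_I\Big(\frac X\theta+\mathsf d\Big)d\tau\le Y(\tau_1)+3\sigma^2\zeta|I|+3\theta^{4/5}.
\end{equation}
Initially $Y\le\theta^{3/4}/8$. Whenever $Y\geq\theta^{3/4}/8$, \eqref{coerc} shows that
$X/\theta+\mathsf d\geq c_s\theta^{-1/36}$, and this exceeds $3\sigma^2\zeta/c$. Applying \eqref{path} from
the last time at which $Y\le\theta^{3/4}/8$, we find that $Y\le\theta^{3/4}/4$ throughout. Hence
\begin{equation}\label{kato}
z\le\tfrac12\theta^{3/4},\qquad\int_I\Big(\frac X\theta+\mathsf d\Big)d\tau\le C\sigma^2|I|+C\theta^{3/4}.
\end{equation}
In particular, the right-hand side of \eqref{mart} is $o(1)(1+|I|)$.

\emph{Step 3: the zonal part.} For $1<|p|\le N$ we have $\dot h_p=-D_ph_p+\theta^{-1}F_p$, where
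$D_p=D_{(0,p)}$. In Duhamel's formula we use Lemma~\ref{lem:F}, and we apply \eqref{kato} on intervals
of length $1/D_p$. This gives
\[
|h_p(\tau)|\le e^{-D_p\tau}|h_p(0)|+C|p|^{5/2}\big(\sigma^2/D_p+\theta^{3/4}\big).
\]
Recall that $D_p\geq c|p|^{12}$, $N^7\le\theta^{-1/2}$ and $N^{2s+6}\le\theta^{-7/6}$. Summing in $p$, we
obtain for small $\sigma$
\begin{gather}
\norm h_{7/2}\le\tfrac14\sqrt{\delta_0}+C\sigma^2+o(1)\le\tfrac12\sqrt{\delta_0},\label{hsmall}\\
\int_I\D(h)\,d\tau\le C_\kappa\delta_0+(C\sigma^4+o(1))|I| .\label{hdiss}
\end{gather}

\emph{Step 4: the energy.} Since $K^{2s}z\le C_s\theta^{1/12}$, we have
\[
\D(P_K\omega)\le\D(h)+o(1),\qquad\mathcal R\le C_\kappa\big(\D(h)+K^{-2}\mathsf d\big)+o(1).
\]
Inserting \eqref{kato} and \eqref{hdiss} in \eqref{Ebal}, we get
\begin{equation}\label{ode}
\Big|\E(\tau_2)-\E(\tau_1)-2\sigma^2\int_I\big(\epsilon-(1+\alpha)\norm{g^1}^2\big)d\tau\Big|
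\le C_\kappa\delta_0+o(1)+(C\sigma^4+o(1))|I| .
\end{equation}
Note that $\E-C_\kappa\delta_0\le\norm{g^1}^2\le\E$. By the choice of $r$ and $R$, the integrand is at
least $\epsilon/2$ when $\E\le2r$, and at most $-\epsilon/2$ when $\E\geq R/2$. For small $\sigma$ we have
$\sigma^2\epsilon>C\sigma^4+o(1)$. Applying \eqref{ode} from the last visit to $[2r,R/2]$ shows that
$3r/2\le\E\le3R/4$ throughout.

This bound, \eqref{kato} and \eqref{hsmall} exclude $\tau_*\le T_\theta$. The three assertions now
follow from \eqref{hdiss}, from \eqref{Zbal} with \eqref{mart}, and from \eqref{ode}, respectively.
\end{proof}

\subsection{Identifying the Fluxes}

We combine Propositions~\ref{prop:entry} and \ref{prop:pers} by the strong Markov property. If $s$ is
large and $4r\le\E(\omega_0)\le R/4$, then
\begin{equation}\label{event}
\PP\big(\text{the bounds of Proposition \ref{prop:pers} hold for all }I\subset[1,T_\theta]\big)
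\geq1-C(Z_0+\sigma^2)-o(1).
\end{equation}
Note also that $\log T_\theta=c_s\nu^{-3/22}$, and that $3/22>1/8$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $r,R$ so that also $4r\le r_0$ and $R_0\le R/4$. In the rescaled variables $Z_0\le z_0$, and
$[T_\nu,2T_\nu]$ becomes an interval $I\subset[1,T_\theta]$ with $|I|\to\infty$. Divide the bounds of
Proposition~\ref{prop:pers} by $\sigma^2|I|$. On the event in \eqref{event}, each of
\[
\sum_{|k|\le K}\rho_k\DD_k,\qquad\Big|\sum_k\rho_k\DD_k-\zeta\Big|,\qquad\Big|\sum_{|k|=1}\DD_k-\epsilon\Big|
\]
is at most $C\sigma^2+o(1)$. We have $\rho_k\geq1-1/\Lambda$ for $|k|>1$, and $\rho_k=1-o(1)$ for $|k|>K$.
So this is a $\delta$-dual cascade when $\sigma^2=\Lambda^{-s}$ is small enough. For small $z_0$ and
$\sigma$, the event has probability at least $1-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{flux} with $K=\infty$,
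\begin{equation}\label{bal}
\sum_k\rho_k\DD_k=\zeta,\qquad\sum_k|k|^{-2}\DD_k=\epsilon+o(1).
\end{equation}
Let $\mu$ be the rescaled stationary law. By \eqref{bal}, $\int Z\,d\mu\le\sigma^2\zeta$ and
$\int\E\,d\mu\le\epsilon+1$. The rescaled kicks are copies of $\xi=\xi'\cos y+\xi''\sin y$. They occur at
rate $\lambda'=\lambda/(\nu\Lambda^s)$, and by assumption $\lambda'\to0$ and $\lambda'T_\theta\to\infty$.

Let $\omega'$ solve \eqref{resc}, without kicks, from the datum $\omega_0+\xi$, where $\omega_0$ has law
$\mu$ and is independent of $\xi$ and $W$. Let $\tau_e$ be an independent exponential time of rate
$\lambda'$. Decomposing the stationary process at its last kick, we have for every functional $H\geq0$
\begin{equation}\label{renew}
\int H\,d\mu=\int_0^\infty\lambda'e^{-\lambda'\tau}\,\EE H(\omega'_\tau)\,d\tau
=\lambda'\,\EE\int_0^{\tau_e}H(\omega'_\tau)\,d\tau .
\end{equation}

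Let $\delta_1>0$. Use Markov's inequality and the fact that $\xi$ has a bounded density on the gravest
modes. These allow us to choose $r,R$, independent of $s$ and $\nu$, so that
$4r\le\E(\omega_0+\xi)\le R/4$ with probability at least $1-\delta_1$. The kick does not change $Z$.
Averaging \eqref{event} over the datum, we see that the bounds of Proposition~\ref{prop:pers} hold for
$\omega'$ on $[1,T_\theta]$ with probability at least $1-\delta_1-C\sigma^2-o(1)$. This event is
independent of $\tau_e$, and on it
\[
\int_0^{\tau_e}\D(\omega'-P_K\omega')\,d\tau\geq\big(\sigma^2\zeta-C\sigma^4-o(1)\big)(\tau_e\wedge T_\theta)-C .
\]
Since $\lambda'\,\EE(\tau_e\wedge T_\theta)\to1$ and $\lambda'\to0$, formula \eqref{renew} gives
\[
\sum_{|k|>K}\rho_k\DD_k\geq(1-\delta_1)\zeta-C\sigma^2-o(1).
\]
By the first identity in \eqref{bal}, the sum of $\DD_k$ over $1<|k|\le K$ is then at most
$C_\kappa\delta_1\zeta+C\sigma^2+o(1)$, and the sum over $|k|>K$ is within the same distance of $\zeta$. By
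the second identity, the sum over $|k|=1$ is within that distance of $\epsilon$. We choose first
$\delta_1$, then $s_0$, and then $\nu$, and we obtain a $\delta$-dual cascade. The bounds on the fluxes
follow from \eqref{flux} and Definition~\ref{def}.
\end{proof}

\end{document}
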